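\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}

\begin{document}

\title{The Generic Cohomology of the Space of Morphisms on Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Levy expected the moduli space $\M_d^n$ of degree $d$ morphisms on $\mathbb{P}^n$ to be rational. This expectation contains the stable rationality problem for the center of the generic division algebra. We prove three results over $\C$, for all $n$ and $d$. First, on every smooth projective model of $\M_d^n$, or of that center, the diagonal is homologous to a constant over a dense open set, with integer coefficients. Hence every cohomology class of positive degree, with any coefficients, is supported on a divisor, as it would be on a rational variety. Second, we compute the stable cohomology of $\PGL(r)$ for every $r$: it vanishes above degree $2$. Third, we bound the index of a Brauer class from below in terms of its divided powers. We do not decide rationality itself.
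\end{abstract}

\section{Introduction and Notation}

\noindent Fix $n\geq 1$ and $d\geq 2$. The morphisms $\mathbb{P}^n\to\mathbb{P}^n$ given by forms of degree $d$ make up an affine variety $\Hom_d^n$, and its quotient by conjugation under $\PGL(n+1)$ is the moduli space $\M_d^n$. Silverman \cite{Sil} showed that $\M_2^1$ is the affine plane. Levy \cite{Lev} showed that $\M_d^1$ is rational for every $d$, and expected the same of $\M_d^n$. The question is repeated in \cite[\S 10]{Survey}.

\medskip The question contains a much older one. When $n+1$ divides $d-1$, the space $\M_d^n$ is stably birational to the space of pairs of matrices of size $r=n+1$ up to simultaneous conjugation. The function field of the latter is the center of the generic division algebra of degree $r$, whose rationality problem goes back to Procesi \cite{Pro}. This center is rational for $r\leq4$ \cite{Pro,For} and for $r=5$ \cite{Bel}. It is stably rational when $r$ divides $420$ (see \cite{BLB}), and retract rational when $r$ is squarefree or twice a squarefree number (see \cite{Sal84}). These results do not reach any $r$ divisible by $8$ or by the square of an odd prime.

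\medskip For such $r$ one looks for obstructions. On a smooth projective stably rational variety $X$, every class in $H^i(X,\Z/\ell)$ with $i>0$ vanishes on a dense open set. For $i=2$, the failure of this condition is the Artin--Mumford obstruction. Saltman ruled out a failure for the center of the generic division algebra when $i=2$ and $i=3$, by proving that its unramified cohomology vanishes in those degrees \cite{Sal85,Sal97}. Bogomolov \cite{Bog87} treated $i=2$ for quotients by any connected group. Each of these arguments is particular to its degree.

\medskip Our main result, Theorem~\ref{diagonal}, treats all degrees at once. Let $X$ be a smooth projective variety stably birational to $\M_d^n$, for any $n$ and $d$, and let $x\in X$. We show that there is a dense open $U\subset X$ such that the diagonal and $U\times\{x\}$ have the same class in $H^*(U\times X,\Z)$. In particular, the restriction $H^i(X,A)\to H^i(U,A)$ is zero for every $i>0$ and every abelian group $A$. The theorem applies equally to the center of the generic division algebra of every degree, and to generically free linear quotients by every simple group of type $A$.

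\medskip The proof goes through the stable cohomology of a group $G$, defined by Bogomolov \cite{Bog92} as the image of $H^*(BG,\Z/\ell)$ in the Galois cohomology of the generic $G$-torsor. The cohomology of $B\PGL(r)$ is notoriously complicated; see \cite{Vis} for prime $r$ and \cite{Gu} for some of its torsion in general. Its stable cohomology was studied for prime $r$ by Tezuka and Yagita \cite{TY}. In section 3 we show that for every $r$, only the Brauer class survives in positive degree (Corollary~\ref{pgl}). For the group $\GL(r)/\mu_m$, which governs $\M_d^n$, everything that survives is a multiple of a divided power of the Brauer class (Theorem~\ref{stable}). As a byproduct, a class of prime exponent $p$ whose $k$th divided power is nonzero has index divisible by $p^k$ (Corollary~\ref{index}). Divided powers of Brauer classes were used by Kahn \cite{Kah} to bound symbol length, and Sivatski \cite{Siv} proved their vanishing for classes with a cyclic splitting field.

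\medskip We never compute $H^*(BG)$. Instead, we shrink the base of a torsor until the torsor comes from a topological vector bundle, and then find the Chern classes of that bundle exactly. Two known ideas enter. One is that the integral cohomology of a generic point has no torsion. This was deduced from the norm residue theorem by Bloch and Srinivas \cite{BS} in degree $3$ and by Colliot-Th\'el\`ene and Voisin \cite{CTV} in general. The other is that the integrality of twisted Chern classes constrains the index of a Brauer class. This is used by Kresch \cite{Kre}, Antieau and Williams \cite{AW}, Hotchkiss \cite{Hot}, and de Jong and Perry \cite{dJP}. What we add is that at the generic point the Chern character itself is integral, and that the resulting constraints are sharp enough to determine the value of every characteristic class.

\medskip These results fall short of Levy's expectation. They prove no new case of rationality or stable rationality, and they do not give a decomposition of the diagonal in the Chow group. We describe the remaining gap at the end of section 4.

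\medskip All varieties are irreducible and defined over $\C$, and cohomology is singular cohomology unless stated otherwise. We identify $\mu_\ell$ with $\Z/\ell$ by means of $e^{2\pi i/\ell}$. Throughout, $r\geq2$ and $m\geq1$ are integers, and
$$G=\GL(r)/\mu_m .$$

\section{The Generic Point of $\M_d^n$}

\noindent A representation $W$ of $G$ is \emph{generically free} if its general point has trivial stabilizer. Some dense open subset $W^\circ\subset W$ is then a $G$-torsor over a variety $W^\circ/G$. We call this the generic torsor $P_W$, and write $W/G$ for the birational class of its base.

\begin{prop}\label{moduli}
Let $r=n+1$ and $m=d-1$. Then $\M_d^n$ is birational to $W/G$ for a generically free representation $W$ of $G$.
\end{prop}

\begin{proof}
Let $V=\C^r$ and $W=\Sym^d(V^*)\otimes V$, so that $\Hom_d^n$ is open in $\mathbb{P}(W)$. A scalar $t\in\GL(r)$ acts on $W$ by $t^{-m}$. Hence the action factors through $G$, and the center of $G$ acts simply transitively on the nonzero points of each line. The quotient of $G$ by its center is $\PGL(r)$. The $G$-orbits in the punctured cone over $\Hom_d^n$ are therefore the conjugacy classes of morphisms, and the stabilizers are their automorphism groups. A general morphism has no nontrivial automorphism \cite[Corollary 3.6]{Lev}.
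\end{proof}

\medskip The next lemma is the usual no-name construction.

\begin{lem}\label{versal}
Let $W$ be generically free, let $F=\C(W/G)$, and let $P\to Y$ be a $G$-torsor. Then $Y'=(P\times W)/G$ is a vector bundle over $Y$. There is an inclusion $F\subset\C(Y')$ such that $P_W$ and $P$ become isomorphic over $\C(Y')$. If $P$ is an open subset of a representation of $G$, then $\C(Y')$ is purely transcendental over $F$.
\end{lem}

\begin{proof}
The first statement is descent for vector bundles. The open subset $(P\times W^\circ)/G$ of $Y'$ maps onto both $Y$ and $W^\circ/G$, and both torsors pull back to $P\times W^\circ$. If $P$ is open in a representation $W'$, this open subset is also open in the vector bundle $(W'\times W^\circ)/G$ over $W^\circ/G$.
\end{proof}

\medskip In particular, the stable birational class of $W/G$ does not depend on $W$. When $r$ divides $m$, the map $g\mapsto([g],(\det g)^{m/r})$ identifies $G$ with $\PGL(r)\times\Gm$. We may then take $W$ to be the sum of two copies of the space of $r\times r$ matrices and the standard character of $\Gm$. This gives the relation with the generic division algebra stated in the introduction.

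\medskip For a variety $Y$ with function field $K$ and an abelian group $A$, we put
$$H^i(K,A)=\varinjlim H^i(U,A),$$
where $U$ runs over the dense Zariski open subsets of $Y$. For $A=\Z/\ell$ this is the Galois cohomology of $K$. A function $f\in K^*$ defines a class $(f)\in H^1(K,\Z)$, the pullback of the generator of $H^1(\C^*,\Z)$, and it reduces to the Kummer class of $f$. We will use three standard facts about coefficients in $\Z/\ell$; see \cite{CTO} and \cite[\S\S 3--4]{CT}.

\begin{itemize}
\item[(a)] A purely transcendental extension $K'/K$ induces an injection on $H^i$.
\item[(b)] Call a class \emph{unramified} if its residue at every discrete valuation trivial on $\C$ is zero. Classes restricted from a smooth projective model are unramified, and inclusions of function fields preserve unramified classes. On a purely transcendental extension of $\C$, every unramified class of positive degree is zero.
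\item[(c)] The class $(t_1)\cdots(t_j)$ has order exactly $\ell$ in $H^j(\C(t_1,\ldots,t_j),\Z/\ell)$.
\end{itemize}

\medskip The one deep input is the norm residue theorem of Rost and Voevodsky \cite{Voe}. It states that the map $\{f_1,\ldots,f_i\}\mapsto(f_1)\cdots(f_i)$ is an isomorphism from the Milnor $K$-group $K_i^M(K)/\ell$ to $H^i(K,\Z/\ell)$, for all $i$ and $\ell$. We recall the consequence drawn in \cite[\S3]{CTV}.

\begin{prop}\label{torsionfree}
The ring $H^*(K,\Z)$ is torsion-free, and $H^*(K,\Z/\ell)=H^*(K,\Z)/\ell$ for every $\ell$. This quotient is generated as a ring by the classes $(f)$.
\end{prop}

\begin{proof}
Products of the classes $(f)$ are integral and span $H^i(K,\Z/\ell)$. Thus the Bockstein map to $H^{i+1}(K,\Z)$ is zero. The long exact sequence gives both assertions.
\end{proof}

\medskip From now on we regard $H^*(K,\Z)$ as a subring of $H^*(K,\Q)$. The Chern character of a vector bundle usually has denominators. At the generic point it has none:

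\begin{thm}\label{integral}
Let $E$ be a topological complex vector bundle on a dense open subset of $Y$. Then $\ch_k(E)\in H^{2k}(K,\Z)$ for every $k$.
\end{thm}

\begin{proof}
Let $R=\varinjlim K^0_{\mathrm{top}}(U)$, with its skeletal filtration $R=R_0\supset R_2\supset\cdots$. This filtration is finite, because the cohomology of every $U$ vanishes above degree $2\dim Y$. The direct limit of the Atiyah--Hirzebruch spectral sequences of the sets $U$ converges to $R$ in total degree zero. Its differentials vanish after tensoring with $\Q$ \cite{AH}, and its $E_2$ page is torsion-free by Proposition~\ref{torsionfree}. By induction on the page, all its differentials are zero. Hence
$$R_{2j}/R_{2j+2}\cong H^{2j}(K,\Z).$$

\medskip Functions $f_1,\ldots,f_{2j}\in K^*$ define, on a small enough $U$, a continuous map $U\to(S^1)^{2j}\to S^{2j}$, where the second map has degree one. The pullback of the Bott element lies in $R_{2j}$. Its leading term and its entire Chern character are both $\pm(f_1)\cdots(f_{2j})$. Let $R'\subset R$ be the subgroup generated by $1$ and all such pullbacks. The Chern character is integral on $R'$.

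\medskip Fix $\ell\geq1$. By Proposition~\ref{torsionfree}, the leading term of any element of $R_{2j}$ is a sum of products of classes $(f)$, plus $\ell$ times an integral class. That integral class is again a leading term, by the degeneration above. Thus $R_{2j}\subset R'+\ell R+R_{2j+2}$ for every $j$, and so $R=R'+\ell R$.

\medskip Now take $\ell=k!$ and write $[E]=y+k!\,z$ with $y\in R'$ and $z\in R$. The class $k!\ch_k(z)$ is an integer polynomial in the Chern classes of $z$, by Newton's identities. Therefore $\ch_k(E)=\ch_k(y)+k!\ch_k(z)$ is integral.
\end{proof}

\section{Characteristic Classes}

\noindent Let $P$ be an algebraic $G$-torsor over a dense open subset of $Y$, and let $K=\C(Y)$. A class $\eta\in H^i(BG,\Z/\ell)$ has a value $\eta(P)\in H^i(K,\Z/\ell)$, and our aim is to find it. The basic example is the Brauer class $\alpha(P)\in H^2(K,\Z/m)$, which is the obstruction to lifting $P$ to $\GL(r)$. By Proposition~\ref{torsionfree}, it is the reduction of an integral class.

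\medskip Let $\widetilde G=\GL(r)\times\Gm$. The map
$$\widetilde G\to G,\qquad (g,s)\mapsto g\,s^{-1/m},$$
is well defined, because the ambiguity in the root lies in $\mu_m$. It is surjective, with central kernel $\{(t,t^m)\}\cong\Gm$. A topological lift of $P$ to $\widetilde G$ consists of a rank $r$ vector bundle $E$ and a line bundle $L$. Consider the commutative square
\begin{equation}\label{square}
\begin{array}{ccc}
\GL(r)\times\Gm & \xrightarrow{\ (g,s)\mapsto gs^{-1}\ } & \GL(r)\\[2pt]
\big\downarrow & & \big\downarrow\\[2pt]
\widetilde G & \longrightarrow & G
\end{array}
\end{equation}
whose left arrow is $(g,s)\mapsto(g,s^m)$. Both vertical arrows have kernel $\mu_m$, and the top arrow identifies the two kernels. Hence $\alpha(P)$ is, up to a universal sign, the obstruction to extracting an $m$th root of $L$. We normalize the sign of $\alpha$ so that $\alpha(P)\equiv c_1(L)\pmod m$.

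\begin{prop}\label{lift}
Let $b\in H^2(K,\Z)$ be any class reducing to $\alpha(P)$, and put $B=b/m\in H^2(K,\Q)$. Over a small enough open set, $P$ has a topological lift $(E,L)$ with $c_1(L)=b$. In $H^*(K,\Q)$ we have
$$\ch(E)=re^{B},\qquad c_j(E)=\binom rj B^j .$$
\end{prop}

\begin{proof}
The homomorphism $g\mapsto(g,1)$ exhibits the extension $\widetilde G\to G$ as the pushout of $\GL(r)\to G$ along $\mu_m\subset\Gm$. The obstruction to a topological lift is therefore the integral Bockstein of $\alpha(P)$, up to sign. It vanishes on a small open set, since $\alpha(P)$ is the reduction of $b$.

\medskip Given one lift $(E,L)$ and a topological line bundle $\Lambda$, the pair $(E\otimes\Lambda,L\otimes\Lambda^{m})$ is another lift. The difference $b-c_1(L)$ is divisible by $m$, and every integral class of degree $2$ is the Chern class of a topological line bundle. After shrinking, we may thus arrange that $c_1(L)=b$.

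\medskip The vertical arrows of \eqref{square} induce isomorphisms on the rational cohomology of classifying spaces. Let $\chi_k\in H^{2k}(BG,\Q)$ be the class that pulls back to $\ch_k$ on $B\GL(r)$. The square shows that $\sum_k\chi_k(P)=\ch(E)e^{-B}$. Since $P$ is algebraic, it becomes trivial on a finite \'etale cover of some open set. Pullback to such a cover is injective on rational cohomology, so $\chi_k(P)=0$ for $k>0$. This proves that $\ch(E)=re^B$. That is the Chern character obtained by setting all $r$ Chern roots equal to $B$, and the formula for $c_j(E)$ follows from Newton's identities.
\end{proof}

\medskip Define
$$g_k=\gcd(r,m^k)\quad(k\geq0),\qquad e_k=g_k/g_{k-1}\quad(k\geq1).$$
Each $e_k$ divides $m$, and $e_1\cdots e_k=g_k$ divides $r$. Theorem~\ref{integral}, applied to $E$ and to $L$, shows that both $rB^k/k!$ and $m^kB^k/k!$ are integral. Consequently
\begin{equation}\label{theta}
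\theta_k(B):=g_k\,\frac{B^k}{k!}\ \in\ H^{2k}(K,\Z).
\end{equation}
These classes account for all characteristic classes:

\begin{thm}\label{stable}
Let $\eta\in H^i(BG,\Z/\ell)$ with $i>0$.
\begin{enumerate}
\item If $i$ is odd, then $\eta(P)=0$ for every $P$.
\item If $i=2k$, there is a unique $\lambda(\eta)\in\Z/\ell$ such that
$$\eta(P)=\lambda(\eta)\,\theta_k(B)$$
for every $P$ and every choice of $b$. Moreover, $e_k\lambda(\eta)=0$.
\item Let $W$ be generically free. If $i=2k$ and $\eta(P_W)$ is unramified, then $\lambda(\eta)=0$.
\end{enumerate}
Hence the stable cohomology of $G$ with coefficients in $\Z/\ell$ is zero in odd degrees, and is cyclic of order dividing $\gcd(\ell,e_k)$ in degree $2k>0$. It contains no nonzero unramified class of positive degree.
\end{thm}

\begin{proof}
By Proposition~\ref{lift}, the class $\eta(P)$ depends only on the pullback of $\eta$ to $B\widetilde G$. The integral cohomology of $B\widetilde G$ is the polynomial ring on $c_1(E),\ldots,c_r(E)$ and $c_1(L)$, and its cohomology modulo $\ell$ is the reduction of this ring. There is nothing in odd degrees, which proves the first statement.

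\medskip Let $i=2k$. A monomial of this degree evaluates to $\kappa B^k$, where the integer $\kappa$ depends only on the monomial. Either $\kappa=m^k$, or $\kappa$ is divisible by $\binom rj$ for some $1\leq j\leq k$. Since $j\binom rj=r\binom{r-1}{j-1}$, the integer $k!\,\kappa$ is divisible by $m^k$ or by $r$, and in either case by $g_k$. The monomial thus evaluates to $(k!\,\kappa/g_k)\,\theta_k(B)$. This equality holds integrally, because $H^*(K,\Z)$ is torsion-free. Summing over the monomials gives the existence of $\lambda(\eta)$.

\medskip For the other assertions we evaluate $\eta$ on flat torsors over $T=(\C^*)^{2k}$. Let $x_1,y_1,\ldots,x_k,y_k$ be the coordinates of $T$, and put $\omega=(x_1)(y_1)\cdots(x_k)(y_k)$.

\begin{lem}\label{test}
Let $a_1,\ldots,a_k$ be positive divisors of $m$ whose product divides $r$. There is an algebraic $G$-torsor on $T$, with a choice of $b$, for which
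$$\theta_k(B)=\frac{g_k}{a_1\cdots a_k}\,\omega .$$
If $a_k=1$, the torsor is pulled back from the first $2k-2$ coordinates.
\end{lem}

\begin{proof}
Write $\C^r=\C^{a_1}\otimes\cdots\otimes\C^{a_k}\otimes\C^{r/(a_1\cdots a_k)}$. On the $j$th factor, let $C_j$ be the diagonal matrix listing the successive powers of $e^{2\pi i/a_j}$, and let $S_j$ be the cyclic shift. Both have order $a_j$, and their commutator is the scalar $e^{\pm2\pi i/a_j}\in\mu_m$. The images of these $2k$ matrices in $G$ therefore commute, and they define a homomorphism $\pi_1(T)=\Z^{2k}\to G$ with finite image. The associated flat torsor is induced from a finite \'etale cover, so it is algebraic. If $a_k=1$, the last two generators act trivially.

\medskip Under the identification $H^2(T,\Z/m)=\Hom(\bigwedge^2\Z^{2k},\Z/m)$, the obstruction to lifting this torsor to $\GL(r)$ is the commutator pairing, up to sign. After exchanging $C_j$ and $S_j$ where necessary, we may take
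$$b=\sum_j\frac m{a_j}(x_j)(y_j),\qquad B=\sum_j\frac{(x_j)(y_j)}{a_j}.$$
The summands commute and have square zero, so $B^k/k!=\omega/(a_1\cdots a_k)$.
\end{proof}

\medskip Let $P_1$ be the torsor of the lemma for $(e_1,\ldots,e_k)$. Then $\eta(P_1)=\lambda(\eta)\,\omega$, and fact (c) shows that $\lambda(\eta)$ is unique. In particular, it is additive in $\eta$.

\medskip Let $P_2$ be the torsor for $(e_1,\ldots,e_{k-1},1)$. Then $\eta(P_2)=e_k\lambda(\eta)\,\omega$. But $P_2$ comes from $(\C^*)^{2k-2}$, which has no cohomology in degree $2k$. Hence $\eta(P_2)=0$, and $e_k\lambda(\eta)=0$ by fact (c).

\medskip Finally, suppose that $\eta(P_W)$ is unramified, and apply Lemma~\ref{versal} to $P_1$. We obtain a purely transcendental extension $K'$ of $\C(T)$, containing $\C(W/G)$, over which $\eta(P_W)=\eta(P_1)$. The field $K'$ is purely transcendental over $\C$, so this class is zero by fact (b). By fact (a), $\lambda(\eta)\,\omega$ is already zero over $\C(T)$. Thus $\lambda(\eta)=0$.

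\medskip The zero class is unramified, so we have also shown that $\eta(P_W)=0$ exactly when $\lambda(\eta)=0$. Therefore $\lambda$ embeds the stable cohomology of degree $2k$ in the $e_k$-torsion of $\Z/\ell$. This gives the last assertions.
\end{proof}

\medskip For the projective linear group, almost nothing is left.

\begin{cor}\label{pgl}
For every $r$ and $\ell$, the stable cohomology of $\PGL(r)$ with coefficients in $\Z/\ell$ is $\Z/\ell$ in degree $0$, is $\Z/\gcd(r,\ell)$ in degree $2$, and is zero in all other degrees. Every characteristic class of degree at least $3$ of an algebraic $\PGL(r)$-torsor, with finite coefficients, vanishes on a dense open set.
\end{cor}

\begin{proof}
Take $m=r$, so that $G\cong\PGL(r)\times\Gm$. We may regard torsors and characteristic classes for $\PGL(r)$ as torsors and characteristic classes for $G$. Here $e_k=1$ for $k\geq2$, so Theorem~\ref{stable} gives the vanishing in degree $1$ and in degrees at least $3$.

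\medskip The group $H^2(B\PGL(r),\Z/\ell)=\Hom(\Z/r,\Z/\ell)$ consists of the classes $\phi\circ\alpha$ for homomorphisms $\phi\colon\Z/r\to\Z/\ell$. On the torsor of Lemma~\ref{test} with $k=1$ and $a_1=r$, such a class takes the value $\phi(1)\,\omega$. So $\lambda(\phi\circ\alpha)=\phi(1)$, and the whole group survives.
\end{proof}

\medskip We close the section by translating \eqref{theta} into a statement about algebras. We write $(u,v)_m$ for the symbol algebra of degree $m$.

\begin{cor}\label{index}
Let $K$ be any field containing $\C$, and suppose that $(u_1,v_1)_m\otimes\cdots\otimes(u_s,v_s)_m$ has index $r$. Then for every $k\geq1$, the divided power
$$\gamma_k=\sum_{j_1<\cdots<j_k}\{u_{j_1},v_{j_1},\ldots,u_{j_k},v_{j_k}\}\in K^M_{2k}(K)$$
is divisible by $m^k/\gcd(r,m^k)$. In particular, if $m=p$ is prime and $\gamma_k$ is not divisible by $p$, then $p^k$ divides $r$.
\end{cor}

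\begin{proof}
Replacing the index by a multiple only weakens the conclusion, so some care is needed when $r=1$. In that case $\gamma_1$ is divisible by $m$, and the argument below applies unchanged with $G=\Gm/\mu_m$ and $E$ a line bundle.

\medskip Choose a central simple algebra $D$ of degree $r$ that is Brauer equivalent to the product. The algebra $D$ and the equivalence are defined over a subfield finitely generated over $\C$, so we may assume that $K$ is a function field. The boundary map of the extension $1\to\Gm\to G\to\PGL(r)\to1$ sends $D$ to $m[D]=0$. Hence $D$ comes from a $G$-torsor $P$, and $\alpha(P)=\pm[D]$.

\medskip We may take $b=\pm\sum_j(u_j)(v_j)$. The summands commute and have square zero. Thus $b^k/k!$ is, up to sign, the sum of products of classes $(u_j)$ and $(v_j)$ that corresponds to $\gamma_k$. Put $q=m^k/g_k$. By \eqref{theta} we have $b^k/k!=q\,\theta_k(B)$, so the image of $\gamma_k$ in $H^{2k}(K,\Z/q)$ is zero. The norm residue theorem shows that $q$ divides $\gamma_k$.
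\end{proof}

\medskip Taking $k=s$ and $m=p$, we find that $(u_1,v_1)_p\otimes\cdots\otimes(u_s,v_s)_p$ is a division algebra whenever the symbol $\{u_1,v_1,\ldots,u_s,v_s\}$ is nonzero modulo $p$.

\section{The Diagonal of $\M_d^n$}

\noindent We now pass from the classifying space to smooth projective models.

\begin{thm}\label{diagonal}
Let $W$ be a generically free representation of $G=\GL(r)/\mu_m$. Let $X$ be a smooth projective variety of dimension $N$ that is stably birational to $W/G$, and let $x\in X$. There is a dense open subset $U\subset X$ such that
$$[\Delta_X]\big|_{U\times X}=[U\times\{x\}]\qquad\text{in }H^{2N}(U\times X,\Z).$$
The restriction $H^i(X,A)\to H^i(U,A)$ is zero for every $i>0$ and every abelian group $A$. In particular, these conclusions hold for every smooth projective model of $\M_d^n$, for all $n\geq1$ and $d\geq2$.
\end{thm}

\begin{proof}
The last sentence follows from the rest by Proposition~\ref{moduli}. We first show that individual classes vanish at the generic point of $X$, and then combine these statements.

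\begin{lem}\label{extend}
Let $Z$ be a smooth projective variety and $Y$ a smooth variety, and let $f\colon Y\dashrightarrow Z$ be a dominant rational map. For every $\xi\in H^i(Z,A)$, the image of $\xi$ in $H^i(\C(Y),A)$ is the restriction of a class in $H^i(Y,A)$.
\end{lem}

\begin{proof}
Resolve the closure of the graph of $f$. This gives a smooth variety $\widetilde Y$, a proper birational morphism $\pi\colon\widetilde Y\to Y$, and a morphism $\widetilde f\colon\widetilde Y\to Z$. The Gysin image $\pi_*\widetilde f^*\xi$ is a class on $Y$. It agrees with $f^*\xi$ on the open set over which $\pi$ is an isomorphism.
\end{proof}

\begin{lem}\label{vanish}
For $i>0$, and for $A=\Z/\ell$ or $A=\Z$, the map $H^i(X,A)\to H^i(\C(X),A)$ is zero.
\end{lem}

\begin{proof}
Let $A=\Z/\ell$. By fact (a), we may replace $X$ by its product with a projective space. We may also add trivial summands to $W$. So we can assume that $\C(X)$ is the field $F=\C(W/G)$. Let $\xi\in H^i(X,\Z/\ell)$, with image $\xi_F$ in $H^i(F,\Z/\ell)$.

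\medskip There is a representation of $G$ with an open subset $P$, whose complement has codimension greater than $i$, such that $P$ is a $G$-torsor over a smooth quasi-projective variety $Y$ \cite[Remark 1.4]{Tot}. The space $P$ is $2i$-connected, so the classifying map $Y\to BG$ is an isomorphism on $H^i$. The same is true for the vector bundle $Y'=(P\times W)/G$ over $Y$.

\medskip Apply Lemma~\ref{extend} to the dominant rational map $Y'\dashrightarrow X$ of Lemma~\ref{versal}. We obtain a class $\eta\in H^i(BG,\Z/\ell)$ such that $\xi_F=\eta(P)=\eta(P_W)$ over $\C(Y')$. The field $\C(Y')$ is purely transcendental over $F$, so $\xi_F=\eta(P_W)$ over $F$ by fact (a). Since $\xi_F$ comes from $X$, it is unramified. Theorem~\ref{stable} now gives $\xi_F=0$.

\medskip Let $A=\Z$. The variety $X$ is unirational, so there is a dominant and generically finite rational map $\mathbb{A}^N\dashrightarrow X$. By Lemma~\ref{extend}, a class $\xi\in H^i(X,\Z)$ dies in $H^i(\C(\mathbb{A}^N),\Z)$. By transfer, its image in $H^i(\C(X),\Z)$ is torsion. That image is zero by Proposition~\ref{torsionfree}.
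\end{proof}

\medskip Write $C^*(\,\cdot\,)$ for integral cochains, viewed in the derived category $D(\Z)$ of abelian groups. For every open $U\subset X$, the K\"unneth formula and Poincar\'e duality on $X$ give
$$H^{2N}(U\times X,\Z)\cong\Hom_{D(\Z)}\bigl(C^*(X),C^*(U)\bigr).$$
The diagonal corresponds to the restriction map. The class of $U\times\{x\}$ corresponds to the composite $C^*(X)\to C^*(x)=\Z\to C^*(U)$. Split $C^*(X)$ as $\Z\oplus C^*(X,x)$. The two maps agree on the first summand, and the second map is zero on $C^*(X,x)$. It therefore suffices to find $U$ for which the restriction
$$\rho\colon C^*(X,x)\to C^*(U)$$
is zero in $D(\Z)$.

\medskip The complex $C^*(X,x)$ is isomorphic to the sum of its shifted cohomology groups. It is thus a finite sum of complexes $\Z[-j]$ with $j\geq1$ and $(\Z/\ell)[-j]$ with $j\geq2$; the second bound holds because $H^1(X,\Z)$ is torsion-free. Naturally in $U$, we have
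$$\Hom\bigl(\Z[-j],C^*(U)\bigr)=H^j(U,\Z),\qquad
\Hom\bigl((\Z/\ell)[-j],C^*(U)\bigr)=H^{j-1}(U,\Z/\ell).$$
Each of the finitely many components of $\rho$ is therefore the restriction to $U$ of a class of positive degree on $X$, with coefficients in $\Z$ or $\Z/\ell$. By Lemma~\ref{vanish}, all of them vanish when $U$ is small enough. This proves the statement about the diagonal. Taking the derived tensor product of $\rho=0$ with $A$ proves the statement about restriction.
\end{proof}

\medskip The case $m=r$ covers the center of the generic division algebra of degree $r$. The theorem also covers the simple groups $\SL(r)/\mu_m$, where $m$ divides $r$. Indeed, such a group $H$ is the kernel of the determinant character of $G$. The quotient $W/H$ is birational to $(W\oplus\det)/G$, and by the no-name construction every generically free linear quotient by $H$ is stably birational to this one.

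\begin{cor}\label{cycles}
Let $X$ be as in Theorem~\ref{diagonal}. For every field $K$ containing $\C$ and every $\ell$, each zero-cycle of degree zero on $X_K$ has trivial class in $H^{2N}_{\text{\rm\'et}}(X_K,\Z/\ell)$.
\end{cor}

\begin{proof}
Every zero-cycle on the smooth variety $X_K$ is rationally equivalent to one supported in $U_K$. Let $z$ be a closed point of $U_K$, with residue field $K'$. Reduce the identity of Theorem~\ref{diagonal} modulo $\ell$, regard it as an identity in \'etale cohomology, and pull it back along $\Spec K'\times X\to U\times X$. It says that the $K'$-points $z$ and $x$ of $X_{K'}$ have the same class. Pushing forward to $X_K$ shows that the class of $z$ is $[K':K]$ times the class of $x$.
\end{proof}

\medskip Theorem~\ref{diagonal} leaves two gaps on the way to a decomposition of the diagonal in the Chow group, which stable rationality would imply. First, the difference $[\Delta_X]-[X\times\{x\}]$ is supported on $(X\setminus U)\times X$ as a cohomology class. We have not shown that it is the class of an algebraic cycle with that support, as the cohomological decomposition of Voisin \cite{Voi} requires. Second, an unramified class of $\C(X)$ need not come from the cohomology of $X$, and our method says nothing about those that do not. Invariants of torsors that are not characteristic classes do occur: the degree $4$ invariant of $\PGL(4)$ found by Rost, Serre, and Tignol \cite{RST} is nonzero, so by Corollary~\ref{pgl} it is an example, although it is ramified. What we have shown is that a zero-cycle obstructing the rationality of $\M_d^n$, for any $n$ and $d$, would have to be invisible to the \'etale cycle class with finite coefficients over every field containing $\C$.

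\end{document}
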